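\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ent}{\mathsf H}
\newcommand{\bi}{\boldsymbol i}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dP}{\mathrm d\Phi}
\newcommand{\pin}{\psi_{\mathrm{in}}}
\newcommand{\pout}{\psi_{\mathrm{out}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
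\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Random tensors with correlated entries]
{Injective Norm Bounds for Gaussian Tensors with Arbitrary Covariance
and for Independent Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We estimate the Euclidean injective norm of random tensors without assuming
that the entries are independent. For every centered Gaussian tensor of fixed
order, the expected norm lies between constant multiples of $\sigma$ and
$\sigma+v\sqrt{\log n\log\log n}$. Here $\sigma^2$ is the largest variance of a
fibre in any orthonormal bases, $v^2$ is the largest eigenvalue of the
covariance, and $n$ is the sum of the dimensions. The second term is optimal up
to the factor $\sqrt{\log\log n}$. Up to constants, this extends the norm bound
of Bandeira, Boedihardjo, and van Handel from matrices to all tensor orders,
where earlier general estimates could lose a power of $n$ even for small $v$.
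We deduce a Bernstein--Rosenthal inequality for arbitrary sums of independent
random tensors. The proof combines matrix inequalities on tensor powers with
Gaussian smoothing and chaining along a martingale.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:main}

Let $d\ge2$, let $n_1,\ldots,n_d$ be positive integers, and put
$n=n_1+\cdots+n_d$. We give $\cH=\R^{n_1}\otimes\cdots\otimes\R^{n_d}$ the
entrywise Euclidean norm $\norm{\cdot}_2$ and view $T\in\cH$ as a multilinear
form. Its \emph{Euclidean injective norm} is
\[
 \norm{T}_{\inj}=\sup_{\norm{x_1}_2,\ldots,\norm{x_d}_2\le1}
 |T(x_1,\ldots,x_d)|.
\]
For matrices this is the operator norm.

Sharp estimates are now available for several models with independent entries.
The i.i.d.\ case was treated by Lucca and Pesenti~\cite{LP26} and by Lin and
Lu~\cite{LL26}. For independent Gaussian entries with standard deviations
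$a_{\bi}$, Dai and Wang~\cite{DW26} sharpened a theorem of
Boedihardjo~\cite{Boed25} to
\begin{equation}\label{eq:DW}
 \E\norm{T}_{\inj}\asymp_d
 \max_{f}\Big(\sum_{\bi\in f}a_{\bi}^2\Big)^{1/2}
 +\max_k a_k^*\sqrt{\log(k+1)}.
\end{equation}
Here $f$ runs over the fibres of the index set, and $(a_k^*)$ lists the
$a_{\bi}$ in decreasing order.

For correlated entries, the natural parameters do not refer to a basis. Let $T$
be a centered, square-integrable random tensor with covariance operator
$\Sigma$, so that $\ip{A}{\Sigma A}=\E\ip{A}{T}^2$ for $A\in\cH$. Define
\begin{align*}
 \sigma(T)^2&=\max_{1\le r\le d}\ \sup_{\norm{x_s}_2\le1,\ s\ne r}
 \E\norm{T(x_1,\ldots,x_{r-1},\,\cdot\,,x_{r+1},\ldots,x_d)}_2^2,\\
 v(T)^2&=\norm{\Sigma}_{\op}.
\end{align*}
If the entries are independent, then $\sigma(T)$ is the first term in
\eqref{eq:DW} and $v(T)=a_1^*$. For Gaussian \emph{matrices} with any
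covariance, the intrinsic freeness theory of Bandeira, Boedihardjo, and van
Handel~\cite{BBvH23} gives
\begin{equation}\label{eq:BBvH}
 \sigma(T)\lesssim\E\norm{T}_{\op}\lesssim\sigma(T)+v(T)(\log n)^{3/2}.
\end{equation}
Brailovskaya and van Handel~\cite{BvH24} extended this theory to sums of
independent matrices. These proofs work with traces and resolvents, which are
not available for the injective norm when $d\ge3$.

For correlated tensors of higher order, the best general estimate known to us
is due to Bandeira, Gopi, Jiang, Lucca, and Rothvoss~\cite{BGJLR25} and
Aden-Ali~\cite{AA25}, following Lata\l a~\cite{Lat06}. Let $s_q^2$ be the
largest expected squared Euclidean norm of a contraction of $T$ with unit
vectors in $d-q$ modes, so that $s_1=\sigma(T)$. For Gaussian $T$,
\begin{equation}\label{eq:AA}
 \E\norm{T}_{\inj}\lesssim_d s_1+\max_{2\le q\le d}s_q^{1/q}s_0^{1-1/q}.
\end{equation}
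The second term can be too large by a power of the dimension. Suppose that
$n_1=\cdots=n_d=N$, and that each fibre contains $\Delta$ entries of variance
one and is otherwise zero. Then \eqref{eq:AA} contains a term of size at least
$(N^{d-1}\Delta)^{1/(2d)}$. For independent entries and $\Delta\ge\log N$, the
true order is $\sqrt\Delta$ by \eqref{eq:DW}. Applying a matrix inequality to a
flattening does not help, because for $d\ge3$ one side of the flattening
contains at least two modes. The question is therefore whether an inequality
like \eqref{eq:BBvH} holds at every order.

\subsection{Main results}
We answer this question affirmatively. Throughout, a subscript $d$ on
$\lesssim$ or $\asymp$ means that the implied constants depend on $d$ alone,
and
\[
 \ell=\log(n+16),\qquad L_n=\ell\log\ell .
\]

\begin{theorem}[Gaussian tensors with arbitrary covariance]\label{thm:gaussian}
Every centered Gaussian tensor $T$ in $\cH$ satisfies
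\[
 \sqrt{2/\pi}\,\sigma(T)\le\E\norm{T}_{\inj}
 \lesssim_d\sigma(T)+v(T)\sqrt{L_n}.
\]
In particular, $\E\norm{T}_{\inj}\asymp_d\sigma(T)$ whenever
$\sigma(T)^2\ge L_n\,v(T)^2$.
\end{theorem}

\begin{remark}[Comparison with earlier results]
Theorem~\ref{thm:gaussian} contains none of the slice parameters
$s_2,\ldots,s_d$, and its leading term has no logarithmic factor. A diagonal
tensor with independent standard Gaussian entries has $\sigma(T)=v(T)=1$ and
expected norm of order $\sqrt{\log n}$. Hence $L_n$ cannot be replaced by
$o(\log n)$. We do not know whether the factor $\log\ell$ can be removed. For
independent entries, the second term of \eqref{eq:DW} remains more precise.

The main content of the theorem is the case $d\ge3$. For $d=2$ it has a smaller
logarithmic factor than \eqref{eq:BBvH}, but \cite{BBvH23} also identifies the
exact leading term, which our method does not.
\end{remark}

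The Gaussian estimate implies a bound for general independent sums.

\begin{theorem}[Sums of independent tensors]\label{thm:sums}
Let $Z_1,\ldots,Z_m$ be independent centered random tensors in $\cH$ with
$R^2=\E\max_k\norm{Z_k}_2^2<\infty$, and let $T=\sum_kZ_k$. Then
\[
 \sigma(T)\le\bigl(\E\norm{T}_{\inj}^2\bigr)^{1/2}
 \lesssim_d\sigma(T)+v(T)\sqrt{L_n}+R\sqrt{\ell L_n}.
\]
\end{theorem}

Here is a dependent model in which all the parameters are explicit.

\begin{corollary}[Dependence within groups]\label{cor:groups}
Partition the index set into groups of size at most $b$, so that distinct
indices in one group differ in every coordinate. Let $T$ be a centered,
square-integrable tensor whose restrictions to the groups are independent. Set
\[
 V^2=\max_f\sum_{\bi\in f}\E T_{\bi}^2,\qquad a_*^2=\max_{\bi}\E T_{\bi}^2 .
\]
If $T$ is Gaussian, then
$V\lesssim\E\norm{T}_{\inj}\lesssim_dV+a_*\sqrt{bL_n}$.
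If instead $|T_{\bi}|\le K$ for all $\bi$, then
\[
 V\le\bigl(\E\norm{T}_{\inj}^2\bigr)^{1/2}\lesssim_dV+K\sqrt{b\,\ell L_n}.
\]
\end{corollary}

Thus the sparse Gaussian example above has expected norm of order
$\sqrt\Delta$ as soon as $\Delta\ge bL_n$, whatever the correlations inside the
groups.

\begin{remark}[Tensor series]
Let $T=\sum_kg_kT_k$, with independent standard Gaussian coefficients. Then
$\sigma(T)^2\le\sum_k\norm{T_k}_{\inj}^2$. The Euclidean case of the type-2
conjecture~\cite[Conjecture~16]{Open25} predicts that $(\E\norm T_{\inj})^2$ is
bounded by this sum up to logarithmic factors. Theorem~\ref{thm:gaussian}
proves this whenever $v(T)^2$ obeys the same bound. For mutually orthogonal
$T_k$ we have $v(T)=\max_k\norm{T_k}_2$, and on $[N]^d$ we have
$\norm{T_k}_2^2\le N^{d-1}\norm{T_k}_{\inj}^2$. So the prediction holds for
every orthogonal series with at least $N^{d-1}$ terms of equal injective norm.
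We do not settle the conjecture in general.
\end{remark}

\subsection{Proof strategy}
The expected norm is, up to a constant, the Gaussian width of the image of a
ball under a multilinear map $\Phi$. Most of the work goes into bounding the
covering numbers of this image at one scale.

As in \cite{vH18,BMM26,DW26}, we replace a point $x$ by the minimizer $u$ of a
regularized approximation problem. We then use its stationarity equation
$u=t\,\dP(u)^*(\Phi(x)-\Phi(u))$. Smoothing all variables on the right with
Gaussian noise, as in \cite{Lat06,AA25}, would bring back the slice parameters.
Instead, we write the right-hand side as a matrix coefficient between tensor
powers of $u$ and $x$. The two variances in the matrix Laplace transform
inequality then correspond to perturbing \emph{either} $\dP(u)^*$ \emph{or}
$\Phi(x)-\Phi(u)$, never both. This is why only $\sigma(T)$ and $v(T)$ appear.
Related representations are used for tensor PCA in \cite{Has20}, and Fock
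spaces are used for matrix concentration in \cite{BKNPW26}.

Two further ideas control the logarithms. A first-order Taylor correction
cancels the largest noise term, so that fewer tensor factors are needed. A
second use of the stationarity equation shows that most of these factors carry
little von Neumann entropy.

Finally, we pass from covering numbers to the width without the loss in
Dudley's inequality. This step is an averaged form of van Handel's contraction
principle~\cite{vH18} and of the linearization in~\cite{DW26}. The geometric
midpoints of \cite{BMM26,DW26} require a preferred basis, and we replace them
by conditional means.

\section{Gaussian tensors with arbitrary covariance}\label{sec:gaussian}

This section is devoted to Theorem~\ref{thm:gaussian}. From now on, all
constants may depend on $d$, and $\norm{\cdot}$ is the Euclidean norm. The
letters $g$ and $\xi$ denote standard Gaussian vectors of the appropriate
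dimension. By homogeneity we assume
\begin{equation}\label{eq:normal}
 \sigma(T)\le1,\qquad v(T)^2\le\kappa:=1/L_n,
\end{equation}
and the goal is $\E\norm T_{\inj}\lesssim1$.

Write $x=(x_1,\ldots,x_d)\in\R^n$ with \emph{blocks} $x_r\in\R^{n_r}$. Let $B$
be the Euclidean unit ball of $\R^n$, and set
\[
 S=\Sigma^{1/2},\qquad\Phi(x)=S(x_1\otimes\cdots\otimes x_d).
\]
We denote the derivative of $\Phi$ by $\dP$, and its restriction to the $r$th
block by $\partial_r\Phi$. By \eqref{eq:normal}, for $x\in B$,
\begin{equation}\label{eq:basic}
 \norm{\Phi(x)}\le\sqrt\kappa,\qquad
 \norm{\partial_r\Phi(x)}_{\HS}\le1,\qquad\norm{\dP(x)}_{\HS}\le\sqrt d .
\end{equation}
For $I\subseteq\{1,\ldots,d\}$, let $\Phi(h_I,x)$ be the value obtained by
replacing $x_r$ with $h_r$ for $r\in I$. The set $\Phi(B)$ is star-shaped about
zero. Hence, for $x\in B$ and $\norm h\le\delta\le2$,
\begin{equation}\label{eq:taylor}
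 \Phi(x+h)=\Phi(x)+\dP(x)h+\sum_{|I|\ge2}\Phi(h_I,x),
 \qquad\Phi(h_I,x)\in4^d\delta^2\,\Phi(B)\quad(|I|\ge2).
\end{equation}

For a bounded set $D$ in a Euclidean space, let
$W(D)=\E\sup_{a\in D}\ip ga$. Let $N(D,\theta)$ be the least number of balls of
radius $\theta$ covering $D$. We use Sudakov's inequality~\cite{LT91},
\[
 \log N(D,\theta)\lesssim W(D)^2/\theta^2,
\]
in which the centres may be taken in $D$.

\subsection{Matrix and entropy estimates}

The first lemma is the matrix Laplace transform method with a reference matrix.
A density matrix is a positive semidefinite matrix of trace one.

\begin{lemma}[Gaussian matrix coefficients]\label{lem:lieb}
Let $A_1,\ldots,A_m:E\to E'$ be linear maps between Euclidean spaces. Let
$\omega,\omega'$ be invertible density matrices on $E,E'$, and let $\lambda>0$.
There is a nonnegative $\Lambda$, depending continuously on $g$ and $(A_c)$,
such that $\E e^\Lambda\le3$ and, for all unit vectors $\psi\in E$ and
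$\psi'\in E'$,
\begin{align*}
 \lambda\sum_cg_c\ip{\psi'}{A_c\psi}\le{}&
 \frac{\lambda^2}4\sum_c\bigl(\norm{A_c\psi}^2+\norm{A_c^*\psi'}^2\bigr)\\
 &-\frac12\ip{\psi}{(\log\omega)\psi}
 -\frac12\ip{\psi'}{(\log\omega')\psi'}+\Lambda .
\end{align*}
In particular, if $E=E'$ and $\mathcal Y$ is a set of unit vectors, then
\begin{equation}\label{eq:nck}
 \E\sup_{y\in\mathcal Y}\Big|\sum_cg_c\ip y{A_cy}\Big|\lesssim
 \sqrt{\log(3\dim E)}\,\sup_{y\in\mathcal Y}
 \Big(\sum_c\bigl(\norm{A_cy}^2+\norm{A_c^*y}^2\bigr)\Big)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Lieb's concavity theorem gives
$\E\tr e^{H+X}\le\tr e^{H+\log\E e^X}$ for a fixed symmetric matrix $H$ and a
random symmetric matrix $X$ \cite[Corollary~3.3]{Tro12}. Put
$\cA_c=\bigl(\begin{smallmatrix}0&A_c^*\\A_c&0\end{smallmatrix}\bigr)$ and
\[
 M=(\log\omega\oplus\log\omega')+\lambda\sum_cg_c\cA_c
 -\frac{\lambda^2}2\sum_c\cA_c^2 .
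\]
Applying the inequality to one $g_c$ at a time yields $\E\tr e^M\le2$. Let
$\Lambda$ be the positive part of the largest eigenvalue of $M$, and evaluate
the quadratic form of $M$ at $(\psi,\psi')/\sqrt2$. For \eqref{eq:nck}, take
$\omega=\omega'=I/\dim E$, apply the result to $\pm g$, and optimize over
$\lambda$.
\end{proof}

For a random unit vector $\psi$, let $\Ent(\psi)=-\tr\rho\log\rho$ be the von
Neumann entropy of $\rho=\E\psi\psi^*$. It is at most the logarithm of the
dimension. Subadditivity and the Araki--Lieb inequality~\cite{AL70} give
\begin{equation}\label{eq:AL}
 |\Ent(\psi\otimes\phi)-\Ent(\psi)|\le\Ent(\phi).
\end{equation}
The next lemma improves this bound when suitable linear maps relate $\phi$ to
$\psi$.

\begin{lemma}[Entropy of one more factor]\label{lem:conditional}
Let $\psi\in E$ and $\phi\in\R^m$ be random unit vectors, and let
$A_1,\ldots,A_m:E_0\to E$ be deterministic linear maps. Suppose that for every
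outcome there is $\psi_0\in E_0$ with $\norm{\psi_0}\le1$ and
\[
 \sum_c\norm{A_c\psi_0-\phi_c\psi}^2\le\epsilon,\qquad
 \sum_c\norm{A_c^*\psi}^2\le b .
\]
Then $\Ent(\psi\otimes\phi)-\Ent(\psi)\le2+\log(1+b)+2\epsilon\log m$.
\end{lemma}
\begin{proof}
Define $\cA\chi=\sum_cA_c\chi\otimes e_c$ and $\Pi=\cA\cA^*+I/m$. Let $\rho$
and $\rho_1$ be the density matrices of $\psi\otimes\phi$ and $\psi$. We use
two standard trace inequalities~\cite{Car10}: the Gibbs variational inequality
$-\tr\rho\log\rho\le\log\tr e^H-\tr\rho H$, and the Golden--Thompson inequality
$\tr e^{H_1+H_2}\le\tr e^{H_1}e^{H_2}$. Taking
$H=\log\Pi+\log(\rho_1+\tau I)\otimes I$ and letting $\tau\downarrow0$, we get
\[
 \Ent(\psi\otimes\phi)-\Ent(\psi)\le
 \log\tr[\Pi(\rho_1\otimes I)]-\tr\rho\log\Pi .
\]
The first trace equals $1+\E\sum_c\norm{A_c^*\psi}^2\le1+b$.

Let $\Pi_s$ be the spectral projection of $\Pi$ for $(0,s]$. Then
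$\norm{\Pi_s\cA}_{\op}^2\le s$. Since
$\norm{\psi\otimes\phi-\cA\psi_0}^2\le\epsilon$, we have
$\tr\rho\Pi_s\le2s+2\epsilon$. As $\Pi\succeq I/m$, it follows that
\[
 -\tr\rho\log\Pi\le\int_{1/m}^1\tr(\rho\Pi_s)\,\frac{\mathrm ds}s
 \le2+2\epsilon\log m.\qedhere
\]
\end{proof}

\subsection{Multi-affine maps and tensor powers}

For a vector $a$ and a tuple of blocks $y=(y_1,\ldots,y_p)$, define the unit
vectors
\[
 \phi(a)=\frac{(1,a)}{\sqrt{1+\norm a^2}},\qquad
 \psi(y)=\phi(y_1)\otimes\cdots\otimes\phi(y_p).
\]
We identify tensor products that differ by a fixed reordering of the factors.

\begin{lemma}[Matrix representation]\label{lem:representation}
Let $f(y,z)$ be an $\R^m$-valued map that is affine in each block of
$y=(y_1,\ldots,y_p)$ and $z=(z_1,\ldots,z_q)$, where $p,q\le2d$. For integers
$J,K\ge1$ there are linear maps $A_1,\ldots,A_m$, depending linearly on $f$,
with the following property. If all blocks of $y,z$ have norm at most one, and
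\[
 \pin=\psi(y)^{\otimes(J-1)}\otimes\psi(z)^{\otimes K},\qquad
 \pout=\psi(y)^{\otimes J}\otimes\psi(z)^{\otimes(K-1)},
\]
then
\begin{align}
 \ip{\pout}{A_c\pin}&=\alpha f_c(y,z),\label{eq:mean}\\
 \sum_c\norm{A_c\pin-\alpha f_c(y,z)\pout}^2
 &\lesssim\frac{\norm{f(y,z)}^2}J
 +\E\norm{f(y+J^{-1/2}\xi,z)-f(y,z)}^2,\label{eq:left}\\
 \sum_c\norm{A_c^*\pout}^2&\lesssim\E\norm{f(y,z+K^{-1/2}\xi)}^2.\label{eq:right}
\end{align}
Here
$\alpha=\prod_i(1+\norm{y_i}^2)^{-1/2}\prod_i(1+\norm{z_i}^2)^{-1/2}\in[4^{-d},1]$.
\end{lemma}
\begin{proof}
Let $E$ be a Euclidean space with orthonormal basis $(e_a)$. Let
$M^J_a:E^{\otimes(J-1)}\to E^{\otimes J}$ insert the factor $e_a$, averaged
over the $J$ possible positions. For a unit vector $\phi\in E$,
\begin{equation}\label{eq:insert}
 (M_a^J)^*\phi^{\otimes J}=\phi_a\phi^{\otimes(J-1)},\qquad
 M_a^J\phi^{\otimes(J-1)}=\phi_a\phi^{\otimes J}
 +J^{-1/2}\iota(e_a-\phi_a\phi).
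\end{equation}
Here $\iota(h)$ is $J^{-1/2}$ times the sum of the $J$ insertions of $h$ into
$\phi^{\otimes(J-1)}$. Thus $\iota$ maps $\phi^\perp$ isometrically into
$(\phi^{\otimes J})^\perp$.

Write $f(y,z)=F((1,y_1),\ldots,(1,y_p),(1,z_1),\ldots,(1,z_q))$ with $F$
multilinear, and set
\[
 A_c=\sum_{a_1,\ldots,a_p,\,b_1,\ldots,b_q}F_c(e_{a_1},\ldots,e_{b_q})
 \bigotimes_{i\le p}M^J_{a_i}\otimes\bigotimes_{i\le q}(M^K_{b_i})^* .
\]
Then \eqref{eq:insert} gives \eqref{eq:mean}. By orthogonality, it also bounds
the left-hand side of \eqref{eq:left} by
\[
 \sum_{\varnothing\ne I\subseteq\{1,\ldots,p\}}J^{-|I|}\norm{F_I}_{\HS}^2 .
\]
Here $F_I$ is $F$ with the arguments in $I$ left free and the others evaluated
at $(1,y_i)$ or $(1,z_i)$.

Since $(1,0)=(1,y_i)-(0,y_i)$, any linear map $\Gamma$ in the $i$th argument
satisfies
$\norm\Gamma_{\HS}^2\le2\norm{\Gamma(1,y_i)}^2+3\norm{\Gamma(0,\cdot)}_{\HS}^2$.
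Applying this in each free argument gives
\[
 \norm{F_I}_{\HS}^2\le3^{|I|}\sum_{I'\subseteq I}\norm{\partial_{I'}f(y,z)}_{\HS}^2,
\]
where $\partial_{I'}$ is the mixed derivative in the blocks $y_i$, $i\in I'$.
Now \eqref{eq:left} follows from
\[
 \E\norm{f(y+J^{-1/2}\xi,z)-f(y,z)}^2
 =\sum_{I'\ne\varnothing}J^{-|I'|}\norm{\partial_{I'}f(y,z)}_{\HS}^2 .
\]
Exchanging the roles of $y$ and $z$, and keeping the term $I=\varnothing$,
proves \eqref{eq:right}.
\end{proof}

\subsection{Regularization and localization}

Fix a scale $0<\theta\le\sqrt\kappa$ and put
\begin{equation}\label{eq:parameters}
 t=\theta^{-2},\qquad K=\lceil\kappa t\rceil,\qquad J=\lceil\sqrt\kappa\,t\rceil .
\end{equation}
Then $t\ge\ell$, $K\le2\kappa t$, and $K\le J\le2\sqrt\kappa\,t$. For $x\in B$,
choose a minimizer $u=\pi(x)$ of
\[
 \norm u^2+t\norm{\Phi(x)-\Phi(u)}^2,\qquad u\in\R^n,
\]
and write $w=\Phi(x)-\Phi(u)$. Comparison with $x$ and differentiation at $u$
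give
\begin{equation}\label{eq:stationary}
 u\in B,\qquad\norm w\le\theta,\qquad u=t\,\dP(u)^*w .
\end{equation}
We first divide $B$ into cells. On each cell, one matrix damps the large
singular values of the derivatives.

\begin{lemma}[Localization of the derivative]\label{lem:cells}
The ball $B$ can be partitioned into at most $e^{Ct}$ cells with the following
property. To each cell we can attach points $x^0,u^0$ and a block-diagonal
matrix $P=\bigoplus_rP_r$, with $0\prec P\preceq I$ and
$\norm{I-P}_{\HS}^2\lesssim t$, such that for $x$ in the cell and $u=\pi(x)$,
\begin{gather}
 \norm{P^{-1}(x-x^0)}\le3,\qquad\norm{P^{-1}(u-u^0)}\le3,\label{eq:centres}\\
 \norm{P\,\dP(u)^*\dP(x')P}_{\HS}\lesssim\theta
 \qquad\text{for }x'\in\{x,u\}.\label{eq:damped}
\end{gather}
\end{lemma}
\begin{proof}
Put $G_r(x)=\partial_r\Phi(x)^*\partial_r\Phi(x)$. Split $\Sigma$ into blocks
$\Sigma_{ab}=\Sigma_{ba}^*$ according to the $r$th index. Then
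$G_r(x)_{ab}=\ip y{\Sigma_{ab}y}$ with $y=\bigotimes_{s\ne r}x_s$. For every
unit product vector $y$,
\[
 \sum_{a,b}\norm{\Sigma_{ab}y}^2=\sum_b\norm{\Sigma(e_b\otimes y)}^2
 \le\kappa\sum_b\norm{S(e_b\otimes y)}^2\le\kappa .
\]
Thus \eqref{eq:nck} gives $W(G_r(B))\lesssim\sqrt{\kappa\ell}\le1$, where the
width refers to the Hilbert--Schmidt inner product.

By Sudakov's inequality, we can partition $B$ into $e^{Ct}$ sets on each of
which
\[
 \norm{G_r(x)+G_r(\pi(x))-\bar G_r}_{\HS}\le\theta\qquad(1\le r\le d)
\]
for fixed matrices $\bar G_r\succeq0$ with $\tr\bar G_r\le2$. Put
$\bar G=\bigoplus_r\bar G_r$ and $P=(I+t\bar G)^{-1/2}$. For $a\ge0$,
\[
 \bigl(1-(1+ta)^{-1/2}\bigr)^2\le ta,\qquad\frac{a^2}{(1+ta)^2}\le\frac at .
\]
Hence $\norm{I-P}_{\HS}^2\le2dt$ and $\norm{P_r\bar G_rP_r}_{\HS}\le2\theta$.
The Hilbert--Schmidt norm is monotone on positive semidefinite matrices, so
$\norm{P_rG_r(x')P_r}_{\HS}\le3\theta$ for $x'\in\{x,u\}$. Applying
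$\norm{X^*Y}_{\HS}^2\le\norm{X^*X}_{\HS}\norm{Y^*Y}_{\HS}$ to each pair of
blocks proves \eqref{eq:damped}.

The ellipsoid $\bar G^{1/2}B$ has width at most $\sqrt{2d}$. We may therefore
subdivide each set into $e^{Ct}$ cells on which
$\norm{\bar G^{1/2}(x-x^0)}\le\theta$ and
$\norm{\bar G^{1/2}(u-u^0)}\le\theta$, with $x^0,u^0\in B$. Since
$\norm{P^{-1}h}^2=\norm h^2+t\norm{\bar G^{1/2}h}^2$, this gives
\eqref{eq:centres}.
\end{proof}

\begin{lemma}[Noise estimates]\label{lem:noise}
Let $x$ belong to a cell, and put $u=\pi(x)$ and $R_u=tP\,\dP(u)^*$. Then
\begin{equation}\label{eq:first}
 \norm{R_u\,\dP(x)P}_{\HS}^2+\norm{R_u\,\dP(u)P}_{\HS}^2
 +\norm{I-P}_{\HS}^2\lesssim t .
\end{equation}
Let $j\ge1$. Suppose that $\zeta\in\R^n$ has independent blocks with
$\E\zeta_r\zeta_r^*\preceq CI$ for all $r$, and
$\E\zeta_r\zeta_r^*\preceq(C/j)I$ for at least two values of $r$. Then
\begin{equation}\label{eq:second}
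 \E\norm{R_u\Phi(\zeta)}^2\lesssim\kappa t^2/j^2 .
\end{equation}
Finally, for every $w'\in\cH$,
\begin{equation}\label{eq:outer}
 \E\norm{tP\,[\dP(u+j^{-1/2}\xi)-\dP(u)]^*w'}^2
 \lesssim\kappa t^2\norm{w'}^2/j .
\end{equation}
\end{lemma}
\begin{proof}
The first bound is Lemma~\ref{lem:cells}. For the other two, note that
$\E\chi\chi^*\preceq\epsilon I$ implies
$\E\norm{M\chi}^2\le\epsilon\norm M_{\HS}^2$.

For \eqref{eq:second}, take $\chi=\bigotimes_r\zeta_r$ and $M=R_uS$. Then
$\epsilon\lesssim j^{-2}$, and $\norm M_{\HS}^2\le d\kappa t^2$ by
\eqref{eq:normal} and \eqref{eq:basic}.

For \eqref{eq:outer}, the $r$th block of $\dP(y)^*w'$ is the contraction of
$Sw'$ with $\bigotimes_{s\ne r}y_s$. This contraction map has Hilbert--Schmidt
norm $\norm{Sw'}\le\sqrt\kappa\norm{w'}$. Expanding the difference gives fewer
than $2^d$ products. Each has at least one noisy factor, so we may take
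$\epsilon=1/j$.
\end{proof}

\subsection{The covering estimate}

We use \eqref{eq:stationary} twice. The first use shows that a high tensor
power of a regularized point has much less entropy than the trivial bound of
order $J\ell$.

\begin{proposition}[Entropy of tensor powers]\label{prop:entropy}
Let $X$ be a random point taking finitely many values in one cell, and let
$U=\pi(X)$. Then $\Ent(\psi(U)^{\otimes J})\lesssim t$.
\end{proposition}
\begin{proof}
Set $Z=\frac13\bigl(P^{-1}(X-x^0),P^{-1}(U-u^0)\bigr)$. By \eqref{eq:centres},
its $2d$ blocks have norm at most one. The map
\[
 f(y,z,z')=tP\,\dP(y)^*\bigl[\Phi(x^0+3Pz)-\Phi(u^0+3Pz')\bigr]
 +(I-P)(u^0+3Pz')
\]
is affine in each block, and $f(U,Z)=U$ by \eqref{eq:stationary}. For $j\ge1$,
\eqref{eq:outer} gives
\[
 \E_\xi\norm{f(U+j^{-1/2}\xi,Z)-U}^2\lesssim\kappa t/j .
\]
Next perturb $Z$. Terms with one noisy block are bounded by \eqref{eq:first},
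and terms with more are bounded by \eqref{eq:second}. Therefore
\[
 \E_\xi\norm{f(U,Z+K^{-1/2}\xi)}^2
 \lesssim1+\frac tK+\frac{\kappa t^2}{K^2}\lesssim\frac1\kappa .
\]

Let $f^{(r)}$ be the $r$th block of $f$. Apply Lemma~\ref{lem:representation}
to the map $(1,f^{(r)})$, with exponents $j$ and $K$, at the point $(U,Z)$.
Multiply the resulting maps $A_c$ by a large constant $C_0$, and put
$\psi_0=\pin/(C_0\alpha\sqrt{1+\norm{U_r}^2})$. Since $\kappa t\ge1$, the
hypotheses of Lemma~\ref{lem:conditional} hold with
\[
 \psi=\psi(U)^{\otimes j}\otimes\psi(Z)^{\otimes(K-1)},\quad
 \phi=\phi(U_r),\quad\epsilon\lesssim\kappa t/j,\quad b\lesssim1/\kappa .
\]
They still hold after tensoring $\psi$ and $\psi_0$ with
$\phi(U_1)\otimes\cdots\otimes\phi(U_{r-1})$, and each $A_c$ with the identity.
We can thus add the factors $\phi(U_1),\ldots,\phi(U_d)$ in turn. Writing
$h_j=\Ent(\psi(U)^{\otimes j}\otimes\psi(Z)^{\otimes(K-1)})$, we obtain
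\[
 h_{j+1}-h_j\lesssim\log(e/\kappa)+\kappa t\ell/j .
\]
The dimension bound gives $h_K\lesssim K\ell$. Summing over $K\le j<J$ and
using $J/K\le2/\sqrt\kappa$, we find
\[
 h_J\lesssim(\sqrt\kappa+\kappa\ell)\,t\log(e/\kappa)\lesssim t,
\]
because $\kappa=1/(\ell\log\ell)$. By \eqref{eq:AL}, removing the copies of
$\psi(Z)$ changes the entropy by at most $CK\ell\lesssim t$.
\end{proof}

To have this entropy bound for both points in \eqref{eq:stationary}, we
regularize twice.

\begin{proposition}[Width of the regularized set]\label{prop:width}
We have $W(\pi(\pi(B)))\lesssim\sqrt t$.
\end{proposition}
\begin{proof}
By Gaussian concentration, the width of a union of $M$ subsets of $B$ exceeds
their largest width by at most $\sqrt{2\log M}$. It therefore suffices to fix
two cells $Q',Q$ and bound $W(\pi(D))$ for a finite set
$D\subseteq\pi(Q')\cap Q$. Let $X=X(g)\in D$ maximize $\ip g{\pi(x)}$, and put
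$U=\pi(X)$. Applying Proposition~\ref{prop:entropy} in $Q'$ and in $Q$ gives
\begin{equation}\label{eq:both}
 \Ent(\psi(X)^{\otimes J})+\Ent(\psi(U)^{\otimes J})\lesssim t .
\end{equation}

Let $P,x^0,u^0$ be attached to $Q$. For $Y,Y'\in\R^n$, define
\begin{align*}
 \Phi_Y(z)&=\Phi(z)+\dP(z)(Y-z)=(1-d)\Phi(z)+\dP(z)Y,\\
 f_{Y,Y'}(y,z,z')&=tP\,\dP(y)^*[\Phi_Y(z)-\Phi_{Y'}(z')]+(I-P)Y' .
\end{align*}
The latter map is affine in each block of $y,z,z'$. For $x\in D$ and
$u=\pi(x)$, let $\nu_x$ be the law of $(Y,Y')=(x+\eta,u+\eta')$, where
$\eta,\eta'$ are independent with law $N(0,\theta^2P^2)$. We estimate $f_{Y,Y'}$
and its two perturbations under $\nu_x$.

First,
\[
 f_{Y,Y'}(u,x,u)=R_uw'+(I-P)(u+\eta'),\qquad
 w'=w+\dP(x)\eta-\dP(u)\eta' .
\]
This vector has mean $u$ by \eqref{eq:stationary}. By \eqref{eq:first}, its
second moment is at most $1+C\theta^2t\lesssim1$.

Second, $\E\norm{w'}^2\lesssim\theta^2$ by \eqref{eq:basic}. Thus
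\eqref{eq:outer} gives
\[
 \E\norm{f_{Y,Y'}(u+J^{-1/2}\xi,x,u)-f_{Y,Y'}(u,x,u)}^2
 \lesssim\kappa t/J\le1 .
\]

Third, for $\zeta=J^{-1/2}\xi$, multilinearity gives
\[
 \Phi_{x+\eta}(x+\zeta)-\Phi_{x+\eta}(x)
 =\sum_{|I|\ge2}(1-|I|)\,\Phi(\zeta_I,x)
 +\sum_{r}\sum_{\substack{I\ne\varnothing\\ r\notin I}}\Phi(\eta_r,\zeta_I,x).
\]
In the last sum, the block $x_r$ is also replaced by $\eta_r$. The terms with a
single noisy block have cancelled. Since $\theta^2\le2/J$, the bound
\eqref{eq:second} applies to every remaining term. The same is true with
$(u,\eta')$ in place of $(x,\eta)$. Hence
\[
 \E\norm{f_{Y,Y'}(u,(x,u)+J^{-1/2}\xi)}^2\lesssim1+\kappa t^2/J^2\lesssim1 .
\]

Let $A_c=A_c(Y,Y')$ be given by Lemma~\ref{lem:representation} for $f_{Y,Y'}$,
with both exponents equal to $J$. At the point $(u,x,u)$, the vectors
$\pin,\pout$ and the number $\alpha$ depend on $x$ but not on $(Y,Y')$. The
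three estimates show that
\begin{equation}\label{eq:averaged}
 \int\ip{\pout}{A_c\pin}\,\mathrm d\nu_x=\alpha\ip u{e_c},\qquad
 \int\sum_c\bigl(\norm{A_c\pin}^2+\norm{A_c^*\pout}^2\bigr)\mathrm d\nu_x\lesssim1 .
\end{equation}

Now evaluate these vectors at $x=X$. Let $\omega$ be the average of
$\E\pin\pin^*$ and the normalized identity, and define $\omega'$ in the same
way from $\pout$. These matrices are deterministic. By \eqref{eq:AL} and
\eqref{eq:both}, the nonnegative random variable
\[
 \Xi=-\ip{\pin}{(\log\omega)\pin}-\ip{\pout}{(\log\omega')\pout}
\]
satisfies $\E\,\Xi\le\Ent(\pin)+\Ent(\pout)+2\log2\lesssim t$.

For each $(Y,Y')$, apply Lemma~\ref{lem:lieb} with $\lambda=\sqrt t$, and call
the resulting variable $\Lambda(g,Y,Y')$. The inequality holds for all unit
vectors simultaneously. We may therefore use it at $x=X(g)$ and integrate
against $\nu_X$. By \eqref{eq:averaged},
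\begin{equation}\label{eq:pac}
 \alpha\sqrt t\,\ip gU\le Ct+\Xi+\int\Lambda\,\mathrm d\nu_X .
\end{equation}
Let $\nu$ be the Gaussian law with the same covariance as $\nu_x$ and mean
$(x^0,u^0)$. By \eqref{eq:centres}, the relative entropy of $\nu_x$ with
respect to $\nu$ is at most $9t$. The Donsker--Varadhan inequality and Jensen's
inequality give
\[
 \E\int\Lambda\,\mathrm d\nu_X\le9t+\log\int\E e^\Lambda\,\mathrm d\nu
 \le9t+\log3 .
\]
The right-hand side of \eqref{eq:pac} is nonnegative, so we may replace
$\alpha$ by $4^{-d}$. Taking expectations proves $\E\ip gU\lesssim\sqrt t$.
\end{proof}

\begin{proposition}[Covering numbers]\label{prop:cover}
For every $\theta>0$, we have $\log N(\Phi(B),\theta)\lesssim\theta^{-2}$.
\end{proposition}
\begin{proof}
Let $\mathcal E=\sup_{\theta>0}\theta^2\log N(\Phi(B),\theta)$. This is finite
because $\Phi(B)$ is bounded and finite-dimensional. Fix $0<\delta\le1$ and
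$\theta\le\sqrt\kappa$. By \eqref{eq:stationary}, every point of $\Phi(B)$ is
within $2\theta$ of $\Phi(\pi(\pi(B)))$. By Proposition~\ref{prop:width} and
Sudakov's inequality, $\pi(\pi(B))$ is covered by $e^{Ct/\delta^2}$ balls of
radius $\delta$ with centres in $B$.

On each ball, expand $\Phi$ about the centre by \eqref{eq:taylor}. The linear
term lies in an ellipsoid of width at most $\sqrt d$, which is covered by
$e^{Ct}$ balls of radius $\theta$. Each remaining term lies in
$4^d\delta^2\Phi(B)$, which is covered by $\exp(16^d\delta^4\mathcal Et)$ such
balls. Consequently,
\[
 \theta^2\log N(\Phi(B),(2^d+3)\theta)\lesssim\delta^{-2}+\delta^4\mathcal E .
\]
For $\theta>\sqrt\kappa$, the left-hand side vanishes by \eqref{eq:basic}. Thus
$\mathcal E\le C(\delta^{-2}+\delta^4\mathcal E)$, with $C$ independent of
$\delta$. Choose $\delta$ so that $C\delta^4\le1/2$.
\end{proof}

\subsection{Chaining along conditional means}

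Dudley's inequality would lose a logarithm at this point. We avoid the loss by
making the contributions of the different scales summable. Two elementary
lemmas are needed. For a matrix $D$ with singular values
$\tau_1\ge\tau_2\ge\cdots$, extended by zeros, put
\[
 \lambda_j(D)=2^{-j}\sum_{i\le2^j}\tau_i .
\]
This is a normalized Ky Fan norm, so it is convex in $D$.

\begin{lemma}[Ellipsoids]\label{lem:ellipsoid}
The set $DB$ is covered by $6^{2^j}$ balls of radius $2\lambda_j(D)$. Moreover,
$\sum_{j\ge0}2^j\lambda_j(D)^2\le8\norm D_{\HS}^2$.
\end{lemma}
\begin{proof}
Let $\lambda=\lambda_j(D)$, which we may assume positive. The semiaxes after
the first $2^j$ are at most $\lambda$. By comparison of volumes, the ellipsoid
with the first $2^j$ semiaxes has a $\lambda$-net of size at most
$\prod_{i\le2^j}(2+4\tau_i/\lambda)$. The arithmetic--geometric mean inequality
bounds this product by $6^{2^j}$. The averages $k^{-1}\sum_{i\le k}\tau_i$ are
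nonincreasing in $k$, so the second assertion follows from Hardy's inequality.
\end{proof}

The second part of the next lemma is a form of the familiar reduction of
covariance by conditioning; see, for example, \cite{Eld20}.

\begin{lemma}[Conditional means]\label{lem:means}
Let $X\in B$ take finitely many values, and let $\mathcal G$ be a
$\sigma$-field generated by functions of $X$. Let $m$ and $\mathsf C$ be the
conditional mean and covariance of $X$ given $\mathcal G$. Then
\begin{equation}\label{eq:defect}
 \norm{\E[\Phi(X)\mid\mathcal G]-\Phi(m)}
 +\norm{\E[\dP(X)\mid\mathcal G]-\dP(m)}_{\op}
 \lesssim\sqrt{\kappa\norm{\mathsf C}_{\op}} .
\end{equation}
Moreover, each atom of $\mathcal G$ can be split into at most $C\ell$ parts,
determined by $X$, so that the new conditional mean $m'$ satisfies
\begin{equation}\label{eq:pin}
 \E\norm{\mathsf C}_{\op}\le4\bigl(\E\norm{m'}^2-\E\norm m^2\bigr)+n^{-4}.
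\end{equation}
\end{lemma}
\begin{proof}
Work on one atom. For a random vector $\chi$ with $\norm\chi\le1$, the
Cauchy--Schwarz inequality gives
\[
 \norm{\E[(X_r-m_r)\otimes\chi]}^2=\sum_a\norm{\E[(X_r-m_r)\chi_a]}^2
 \le\norm{\mathsf C}_{\op}\sum_a\E\chi_a^2\le\norm{\mathsf C}_{\op}.
\]
Replacing one factor at a time, we obtain
$\norm{\E\bigotimes_{r\in I}X_r-\bigotimes_{r\in I}m_r}\le d\norm{\mathsf C}_{\op}^{1/2}$
for every $I$. Since $\norm S_{\op}\le\sqrt\kappa$, this proves
\eqref{eq:defect}.

On each atom, choose a unit top eigenvector $e$ of $\mathsf C$, and put
$\zeta=\ip{X-m}e\in[-2,2]$. Let one part be $\{|\zeta|\le n^{-2}\}$. Divide the
rest according to the sign of $\zeta$ and the dyadic interval containing
$|\zeta|$. On each of these latter parts, $|\zeta|\le2|\ip{m'-m}e|$. Averaging
over all atoms gives
$\E\norm{\mathsf C}_{\op}=\E\zeta^2\le4\E\norm{m'-m}^2+n^{-4}$, which is
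\eqref{eq:pin}.
\end{proof}

\begin{proposition}[Width of the multilinear image]\label{prop:chain}
We have $W(\Phi(B))\lesssim1$.
\end{proposition}
\begin{proof}
It suffices to bound $\E\ip g{\Phi(X)}$ when $X=X(g)\in B$ takes finitely many
values. For $j\ge0$, let $\delta_j$ be the minimum of $\E\norm{\Phi(X)-Z}$ over
all functions $Z$ of $X$ with at most $\exp(2^j)$ values. Let $Z_j$ attain the
minimum. After projecting onto a ball, we may assume
$\norm{Z_j}\le\sqrt\kappa$. For large $j$ we have $Z_j=\Phi(X)$, so
\[
 \Gamma=\sum_{j\ge0}2^{j/2}\delta_j<\infty .
\]

Put $Z_{-1}=0$. Then $\ip g{Z_j-Z_{j-1}}\le\norm{Z_j-Z_{j-1}}M_j$, where $M_j$
is the maximum of at most $\exp(2^{j+1})$ standard Gaussian variables. A union
bound gives $\E(M_j-3\cdot2^{j/2})_+\le\exp(-2^j)$. Summing over $j$ yields
\[
 \E\ip g{\Phi(X)}\lesssim1+\Gamma .
\]
It remains to prove $\Gamma\lesssim1$.

Let $j_0$ and $j_1$ be the least integers with $2^{j_0}\ge\ell$ and
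$2^{j_1}\ge n^2$. Then $j_0\le j_1\lesssim\ell$. The map $\Phi$ is
$\sqrt d$-Lipschitz on $B$, and $N(B,\epsilon)\le(3/\epsilon)^n$ for
$\epsilon\le1$. Therefore
\begin{equation}\label{eq:ends}
 \delta_j\le\sqrt\kappa\quad(j\ge0),\qquad
 \delta_j\lesssim\exp(-2^j/n)\le\exp(-2^{j/2})\quad(j\ge j_1).
\end{equation}

We construct $\sigma$-fields in stages $j=j_0,j_0+1,\ldots$, starting from the
trivial one. In stage $j$, adjoin $Z_j$ and then perform
$\lceil2^j/\log\ell\rceil$ successive refinements from Lemma~\ref{lem:means}.
Let $q_j$ be the increase of $\E\norm m^2$ during this stage, so that
$\sum_jq_j\le1$. Let $\cF_j$ be the field immediately before the refinement
with the smallest increase in stage $j$. The fields $\cF_j$ increase, $Z_j$ is
$\cF_j$-measurable, and $\cF_j$ has at most $\exp(C2^j)$ atoms.

Write $m^j$ and $\mathsf C_j$ for the conditional mean and covariance of $X$
given $\cF_j$, and set
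\[
 D_j=\E[\dP(X)\mid\cF_j],\qquad
 \epsilon_j=\E\sqrt{\kappa\norm{\mathsf C_j}_{\op}} .
\]
By \eqref{eq:pin}, $\E\norm{\mathsf C_j}_{\op}\le4q_j2^{-j}\log\ell+n^{-4}$.
Fix an integer $k\ge1$, to be chosen below. The Cauchy--Schwarz inequality
gives
\begin{equation}\label{eq:eps}
 \sum_{j=j_0}^{j_1+k}2^{j/2}\epsilon_j\le C_k\sqrt{\kappa\,\ell\log\ell}=C_k .
\end{equation}
The measurability of $Z_j$ and \eqref{eq:defect} give
\begin{equation}\label{eq:approx}
 \E\norm{\Phi(X)-\Phi(m^j)}\le2\delta_j+C\epsilon_j .
\end{equation}

For $j_0\le j\le j_1$, put $\eta=m^{j+k}-m^j$. Let $h_j$ be the least positive
multiple of $1/n$ that is at least $\norm\eta$. It takes at most $2n$ values.
Orthogonality of martingale increments gives
\begin{equation}\label{eq:increments}
 \sum_{j=j_0}^{j_1}\E h_j^2\le2k+2(j_1+1)n^{-2}\lesssim k .
\end{equation}
By \eqref{eq:taylor},
\[
 \Phi(m^{j+k})=\Phi(m^j)+D_j\eta+\sum_{|I|\ge2}\Phi(\eta_I,m^j)
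 +(\dP(m^j)-D_j)\eta .
\]
The last term has expected norm at most $C\epsilon_j$ by \eqref{eq:defect}.

Fix an atom of $\cF_j$ and a value of $h_j$. By Lemma~\ref{lem:ellipsoid}, we
can approximate $D_j\eta$ within $2h_j\lambda_j(D_j)$ using $6^{2^j}$ points.
By \eqref{eq:taylor} and Proposition~\ref{prop:cover}, we can approximate each
$\Phi(\eta_I,m^j)$ within $Ch_j^22^{-j/2}$ using $\exp(2^j)$ points. Since
$\log(2n)\lesssim2^j$, the resulting approximation of $\Phi(m^{j+k})$ is a
function of $X$ with at most $\exp(2^{j+c})$ values. Here the integer $c$
depends on $d$ but not on $k$. Together with \eqref{eq:approx}, this yields
\begin{equation}\label{eq:recursion}
 \delta_{j+c}\le2\delta_{j+k}+C(\epsilon_j+\epsilon_{j+k})
 +C\,\E\bigl[h_j\lambda_j(D_j)+2^{-j/2}h_j^2\bigr].
\end{equation}

By convexity of $\lambda_j$, Lemma~\ref{lem:ellipsoid}, and \eqref{eq:basic},
\[
 \sum_{j\ge j_0}2^j\,\E\lambda_j(D_j)^2
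 \le\E\sum_{j\ge0}2^j\lambda_j(\dP(X))^2\le8d .
\]
Multiply \eqref{eq:recursion} by $2^{(j+c)/2}$ and sum over $j_0\le j\le j_1$.
Use the last bound together with \eqref{eq:eps}, \eqref{eq:increments}, and the
Cauchy--Schwarz inequality. The terms of $\Gamma$ with index below $j_0+c$ or
above $j_1+c$ have bounded sum by \eqref{eq:ends}. We obtain
\[
 \Gamma\le2^{1+(c-k)/2}\,\Gamma+C_k .
\]
Taking $k=c+4$ proves $\Gamma\lesssim1$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaussian}]
We may assume $\Sigma\ne0$. Dividing $T$ by $\sigma(T)+v(T)\sqrt{L_n}$ gives
\eqref{eq:normal}. The tensor $T$ has the same law as $Sg$, and
$d^{-1/2}(x_1,\ldots,x_d)\in B$ whenever all blocks have norm at most one.
Proposition~\ref{prop:chain} therefore gives
\[
 \E\norm T_{\inj}\le d^{d/2}W(\Phi(B))\lesssim1 .
\]

For the lower bound, contract $T$ with fixed unit vectors in all modes but one.
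The result is a centered Gaussian vector $\gamma$ with
$\norm\gamma\le\norm T_{\inj}$. In an eigenbasis of its covariance, Jensen's
inequality gives
\[
 \E\norm\gamma\ge\norm{(\E|\gamma_i|)_i}
 =\sqrt{2/\pi}\,(\E\norm\gamma^2)^{1/2}.
\]
Maximizing over the mode and the unit vectors finishes the proof.
\end{proof}

\section{Sums of independent tensors}\label{sec:sums}

We now prove Theorem~\ref{thm:sums} and Corollary~\ref{cor:groups}. After
symmetrization, the sum is conditionally Gaussian with a random covariance. It
remains to average the two parameters of that covariance.

\subsection{Averaging the covariance parameters}

The next lemma follows Rudelson's self-bounding argument~\cite{Rud99}. We need
it for an arbitrary set of unit vectors, because $\sigma(T)$ is a supremum over
product vectors only.

\begin{lemma}[Positive semidefinite sums]\label{lem:psd}
Let $X_1,\ldots,X_m$ be independent, integrable, positive semidefinite
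$M\times M$ matrices, and let $\mathcal Y$ be a set of unit vectors. Then
$\Theta=\sup_{y\in\mathcal Y}\sum_k\ip y{X_ky}$ satisfies
\[
 \E\Theta\lesssim\sup_{y\in\mathcal Y}\sum_k\E\ip y{X_ky}
 +\log(3M)\,\E\max_k\norm{X_k}_{\op}.
\]
\end{lemma}
\begin{proof}
Call the two terms on the right $a$ and $b$. Gaussian symmetrization gives
\[
 \E\Theta\le a+\sqrt{2\pi}\,\E\sup_{y\in\mathcal Y}\Big|\sum_kg_k\ip y{X_ky}\Big|.
\]
For $y\in\mathcal Y$ we have
$\sum_k\norm{X_ky}^2\le\Theta\max_k\norm{X_k}_{\op}$. Apply \eqref{eq:nck}
conditionally on the $X_k$, and then the Cauchy--Schwarz inequality. This gives
$\E\Theta\le a+C\sqrt{b\,\E\Theta}$, which implies the claim.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
The lower bound follows by contracting $T$ with fixed unit vectors in all modes
but one.

For the upper bound, put $T'=\sum_kg_kZ_k$, with $g$ independent of $(Z_k)$.
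Let $\hat\sigma$ and $\hat v$ be the parameters of $T'$ conditionally on
$(Z_k)$. The first and second moments of a Gaussian norm are
comparable~\cite{LT91}. Thus symmetrization and Theorem~\ref{thm:gaussian} give
\[
 \E\norm T_{\inj}^2\lesssim\E\norm{T'}_{\inj}^2
 \lesssim\E\hat\sigma^2+L_n\,\E\hat v^2 .
\]
Apply Lemma~\ref{lem:psd} to the rank-one operators $Z_kZ_k^*$ on $\cH$, with
$\mathcal Y$ the whole unit sphere. This gives
$\E\hat v^2\lesssim v(T)^2+R^2\ell$.

Next let $Z_{k,r}:\bigotimes_{s\ne r}\R^{n_s}\to\R^{n_r}$ be the flattening of
$Z_k$. Apply the lemma to $Z_{k,r}^*Z_{k,r}$, with $\mathcal Y$ the set of unit
product vectors. Since $\norm{Z_{k,r}}_{\op}\le\norm{Z_k}_2$, summing over $r$
gives $\E\hat\sigma^2\lesssim\sigma(T)^2+R^2\ell$. These bounds prove the
theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Distinct entries with the same $r$th index lie in different groups, so they are
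uncorrelated. Hence
\[
 \E\norm{T(x_1,\ldots,x_{r-1},\,\cdot\,,x_{r+1},\ldots,x_d)}^2
 =\sum_{\bi}\E T_{\bi}^2\prod_{s\ne r}(x_s)_{i_s}^2,
\]
which shows that $\sigma(T)=V$. The covariance is block diagonal, with blocks
of trace at most $ba_*^2$. Therefore $v(T)\le a_*\sqrt b$, and
Theorem~\ref{thm:gaussian} gives the Gaussian assertion. In the bounded case,
let the $Z_k$ be the restrictions of $T$ to the groups. Then $a_*\le K$ and
$R\le K\sqrt b$, so Theorem~\ref{thm:sums} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA25} I.~Aden-Ali, \emph{On the injective norm of sums of random
tensors and the moments of Gaussian chaoses}, arXiv:2503.10580.

\bibitem{AL70} H.~Araki and E.~H.~Lieb, \emph{Entropy inequalities}, Comm.
Math. Phys. 18 (1970), 160--170.

\bibitem{BBvH23} A.~S.~Bandeira, M.~T.~Boedihardjo, and R.~van Handel,
\emph{Matrix concentration inequalities and free probability}, Invent. Math.
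234 (2023), 419--487.

\bibitem{Open25} A.~S.~Bandeira, D.~Dmitriev, K.~Lucca, P.~Nizi\'c-Nikolac, and
A.~R\"odder, \emph{Randomstrasse101: Open problems of 2025}, arXiv:2603.29571.

\bibitem{BGJLR25} A.~S.~Bandeira, S.~Gopi, H.~Jiang, K.~Lucca, and T.~Rothvoss,
\emph{A geometric perspective on the injective norm of sums of random tensors},
arXiv:2411.10633.

\bibitem{BKNPW26} A.~S.~Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti,
and R.~Wang, \emph{Matrix concentration and equivalent operators on Fock
spaces}, arXiv:2610.01982.

\bibitem{BMM26} W.~Bednorz, R.~Martynek, and R.~Meller, \emph{A candidate proof
of the sharp Lata\l a--Strzelecka Gaussian matrix bound}, arXiv:2609.22927.

\bibitem{Boed25} M.~T.~Boedihardjo, \emph{Injective norm of random tensors with
independent entries}, arXiv:2412.21193.

\bibitem{BvH24} T.~Brailovskaya and R.~van Handel, \emph{Universality and sharp
matrix concentration inequalities}, Geom. Funct. Anal. 34 (2024), 1734--1838.

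\bibitem{Car10} E.~Carlen, \emph{Trace inequalities and quantum entropy: an
introductory course}, Contemp. Math. 529 (2010), 73--140.

\bibitem{DW26} G.~Dai and K.~Wang, \emph{Sharp injective norm bounds for
inhomogeneous Gaussian tensors and sparse extensions}, arXiv:2611.02813.

\bibitem{Eld20} R.~Eldan, \emph{Taming correlations through entropy-efficient
measure decompositions with applications to mean-field approximation}, Probab.
Theory Related Fields 176 (2020), 737--755.

\bibitem{Has20} M.~B.~Hastings, \emph{Classical and quantum algorithms for
tensor principal component analysis}, Quantum 4 (2020), 237.

\bibitem{Lat06} R.~Lata\l a, \emph{Estimates of moments and tails of Gaussian
chaoses}, Ann. Probab. 34 (2006), 2315--2331.

\bibitem{LT91} M.~Ledoux and M.~Talagrand, \emph{Probability in Banach Spaces},
Springer, 1991.

\bibitem{LL26} Z.~Lin and H.~Lu, \emph{Sharp fiber comparisons for random
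tensors}, arXiv:2610.39389.

\bibitem{LP26} K.~Lucca and L.~Pesenti, \emph{Norm bounds for sparse random
tensors and spectral gap of random hypergraphs}, arXiv:2607.07308.

\bibitem{Rud99} M.~Rudelson, \emph{Random vectors in the isotropic position},
J. Funct. Anal. 164 (1999), 60--72.

\bibitem{Tro12} J.~A.~Tropp, \emph{User-friendly tail bounds for sums of random
matrices}, Found. Comput. Math. 12 (2012), 389--434.

\bibitem{vH18} R.~van Handel, \emph{Chaining, interpolation and convexity II:
The contraction principle}, Ann. Probab. 46 (2018), 1764--1805.

\end{thebibliography}
\end{document}
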